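\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem*{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A (Physical Fields)}
\newtheorem*{theoremB}{Theorem B (Complex Fields)}
\newtheorem*{theoremC}{Theorem C (Influence Inequality)}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}

\title[A Lee-Yang theorem for the Potts Model]{A Lee-Yang theorem for the Potts Model:\\ the Cayley Tree is extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z_\Gamma$ be the partition function of the ferromagnetic $q$-state Potts Model on a finite graph $\Gamma$, viewed as a polynomial in $z=e^{-h}$, where the field $h$ acts on one color. For $q=2$ the Lee-Yang theorem excludes zeros from the unit disc. For $q\geq3$, Pannipitiya and Roeder showed that the zeros for the binary Cayley Tree can accumulate at physical values $z<1$. We determine how far this phenomenon can reach on arbitrary graphs. The closure of the set of zeros of all graphs of maximum degree $\Delta$, at all temperatures, meets $[0,1]$ in exactly $[z_c,1]$, where $z_c=z_c(q,\Delta)$ is the critical point of the Cayley Tree of degree $\Delta$ and is given by an explicit formula. For example, the $3$-state model on $\mathbb{Z}^3$ has no phase transition at any temperature once $h>0.0152$. We also prove that no graph has a zero in the disc $|z|<1/(q-1)$. This radius is optimal.

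The first result rests on a correlation inequality, proved by a maximum principle, and on a recursion for arbitrary graphs that replaces the renormalization mapping of the tree. The second uses a contraction argument that applies to every interaction given by a metric.
\end{abstract}

\maketitle

\section{Introduction}

We ask what remains of the Lee-Yang theorem when the Ising Model is replaced by the Potts Model. The proofs use only standard facts about the random-cluster model, recalled in Section~\ref{SEC:BACKGROUND}, and elementary complex analysis.

\subsection{Lee-Yang zeros for the Ising Model}
The partition function of a finite spin system is positive at physical values of the parameters. A phase transition can occur only where its complex zeros approach those values as the system grows. For the ferromagnetic Ising Model, Lee and Yang \cite{LY} proved that all zeros in the field variable $z$ lie on the unit circle. Their theorem holds for every graph and every temperature. It therefore rules out phase transitions at non-zero field, even on lattices where nothing can be computed exactly.

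\subsection{The Potts Model and its Lee-Yang zeros}
Let $\Gamma=(V,E)$ be a finite graph. We allow parallel edges but no loops. Fix an integer $q\geq2$ and write $a=q-1$. Each edge has a coupling $J_e>0$ and each vertex has a field $h_v$, with the temperature absorbed into both. Put $t_e=e^{-J_e}$ and $z_v=e^{-h_v}$. The partition function is
\begin{equation}\label{EQN:Z}
Z_\Gamma=\sum_{\sigma:V\to\{0,\dots,q-1\}}\ \prod_{\substack{e=uv\in E\\ \sigma(u)\neq\sigma(v)}}t_e\prod_{\substack{v\in V\\ \sigma(v)\neq0}}z_v .
\end{equation}
For real parameters, the normalized terms of this sum define the Potts measure $P$. Positive fields favor the color $0$. The \emph{Lee-Yang zeros} are the roots of $Z_\Gamma$ when every $z_v$ equals the same complex number $z$. Up to a monomial factor, (\ref{EQN:Z}) is the function studied in \cite{PR}.

When $q\geq3$ the circle theorem fails, and so does its physical consequence. Pannipitiya and Roeder \cite{PR} proved that the zeros for the binary Cayley Tree accumulate at a point of $(0,1)$ for a whole interval of temperatures. Transitions at positive field also occur on $\mathbb{Z}^d$ \cite{BBL,BCC}. A Lee-Yang theorem for the Potts Model must therefore say how strong a field is needed to exclude them.

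\subsection{Main Results}
For an integer $\Delta\geq3$, let $\mathcal{B}(q,\Delta)\subset\mathbb{C}$ be the closure of the set of Lee-Yang zeros of all graphs of maximum degree at most $\Delta$, with all choices of positive couplings. Define $y_0\geq y_*\geq0$ by
\begin{equation}\label{EQN:Y}
y_0=\tfrac12\log(q-1),\qquad \sinh y_*=\frac{\Delta-2}{\Delta}\,\sinh y_0,
\end{equation}
and let
\begin{equation}\label{EQN:HC}
h_c=h_c(q,\Delta)=\Delta y_*-(\Delta-2)y_0,\qquad z_c=z_c(q,\Delta)=e^{-h_c}.
\end{equation}
Since $\sinh$ is strictly convex on $[0,\infty)$, we have $h_c\geq0$, with equality only for $q=2$.

\begin{theoremA}
Let $q\geq2$ and $\Delta\geq3$.
\begin{itemize}
\item[(i)] For every $h_0>h_c(q,\Delta)$ there is an $\epsilon>0$ with the following property. Let $\Gamma$ have maximum degree at most $\Delta$, fields $h_v\geq h_0$ and couplings $J_e>0$. Then $Z_\Gamma\neq0$ at all complex fields $h_v^\bullet$ and couplings $J_e^\bullet$ such that
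\begin{equation}\label{EQN:PERT}
|h_v^\bullet-h_v|\leq\epsilon h_v\qquad\mbox{and}\qquad|J_e^\bullet-J_e|\leq\epsilon\min\{1,J_e\}.
\end{equation}
\item[(ii)] $\mathcal{B}(q,\Delta)\cap[0,1]=[z_c(q,\Delta),1]$.
\end{itemize}
\end{theoremA}

The zeros needed for (ii) all come from trees. Thus cycles never carry a phase transition to a stronger field than trees of the same degree do.

\begin{corollary}
For $d\geq2$, the free energy of the nearest-neighbor $q$-state Potts Model on $\mathbb{Z}^d$ is a real analytic function of $(J,h)$ on the region $J>0$, $h>h_c(q,2d)$.
\end{corollary}

For $q=3$ this covers $h>0.0104$ on $\mathbb{Z}^2$ and $h>0.0152$ on $\mathbb{Z}^3$.

Our second result concerns fields with arbitrary imaginary part. It needs no bound on the degree.

\begin{theoremB}
For every graph and all couplings $J_e>0$ we have $Z_\Gamma\neq0$ whenever $|z_v|<1/(q-1)$ for all $v$.

More generally, let $X$ be a finite set containing an element $0$. Give each edge a metric $d_e$ on $X$, and give each vertex a function $\lambda_v:X\to\mathbb{C}$ with $\sum_{c\neq0}|\lambda_v(c)|<|\lambda_v(0)|$. Then
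\[
\sum_{\sigma:V\to X}\ \prod_{e=uv\in E}e^{-d_e(\sigma(u),\sigma(v))}\prod_{v\in V}\lambda_v(\sigma(v))\neq0 .
\]
\end{theoremB}

\begin{remark}
For $q=2$ this is the circle theorem, by the symmetry $z\mapsto1/z$. The radius is optimal for every $q$. Indeed, at infinite temperature $Z_\Gamma=(1+(q-1)z)^{|V|}$, so every graph has zeros near $-1/(q-1)$ when its couplings are small.
\end{remark}

The main input for Theorem A is an inequality for real parameters. For $u\in V$ let
\begin{equation}\label{EQN:X}
x_u=\log\frac{P(\sigma(u)=0)}{P(\sigma(u)=1)},\qquad\mbox{and put}\qquad h_1=2y_0-\frac{2\Delta}{\Delta-2}\tanh y_* .
\end{equation}

\begin{theoremC}
Suppose that $\Gamma$ has maximum degree at most $\Delta$ and that $h_v\geq h_c(q,\Delta)$ for all $v$. Then for every $u\in V$ and all couplings $J_e>0$,
\[
\sum_{v\in V}(h_v-h_c)\,\frac{\partial x_u}{\partial h_v}\ \leq\ x_u-h_1 .
\]
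\end{theoremC}

\begin{remark}
For $q=2$ we have $h_c=h_1=0$, and Theorem C is a consequence of the concavity inequality of Griffiths, Hurst and Sherman \cite{GHS}. For $q\geq3$ concavity fails already for a single edge.
\end{remark}

\subsection{Comparison with the binary Cayley Tree and with mean-field theory}
Theorem~A of \cite{PR} shows that the zeros for the binary Cayley Tree accumulate at a point $\mathcal{Z}_q(t)<1$ when $t_1(q)<t\leq t_2(q)$. Here $t_1(q)=1/(q+1)$, and $t_2(q)$ is the positive root of $9(q-1)t^2-(q-2)t-1$. For $\Delta=3$ and $q\geq 3$, formula (\ref{EQN:HC}) reads
\[
z_c(q,3)=\frac{1}{27(q-1)\,t_2(q)^3}=\mathcal{Z}_q(t_2(q)).
\]
So the endpoint of the curve computed in \cite{PR} is the exact threshold for all graphs of maximum degree three.

Since the inverse of $\sinh$ is concave on $[0,\infty)$, we have $y_*\leq y_0-\frac2\Delta\tanh y_0$. Hence $h_c(q,\Delta)$ is at most
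\[
h_{\rm MF}=\log(q-1)-\frac{2(q-2)}{q},
\]
and it tends to this value as $\Delta\to\infty$. This is the critical field of the Curie-Weiss Potts Model \cite{GRW}. If $h_0>h_{\rm MF}$, the proof of Theorem A(i) gives one $\epsilon$ for all degrees.

\subsection{Related Works}
Lee-Yang zeros of the Potts Model were computed numerically by Kim and Creswick \cite{KC}, and on recursive lattices by Ghulghazaryan, Ananikian and Sloot \cite{GAS}. Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK} located them in regimes where contour expansions converge. As far as we know, earlier results valid at all temperatures were perturbative in the field. For instance, Hansen and Klausen \cite{HK} proved analyticity in the temperature on $\mathbb{Z}^d$ above an explicit field, which in our normalization is about $10.3$ when $q=d=3$. Barvinok \cite{Ba} gives zero-free regions in which the required field grows with the interaction.

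For two-state systems much more is known. Peters and Regts \cite{PeR} showed that Cayley Trees govern the Ising zeros of bounded degree graphs; see \cite{CHJR} for the trees themselves. Guo and Lu \cite{GL} identified the critical field of the tree as a threshold for ferromagnetic two-spin systems, and Guo, Liu and Lu \cite{GLL} studied the corresponding zeros. The arguments of \cite{PeR,GL} pass from trees to graphs through the tree of self-avoiding walks, which is not available for $q\geq3$.

We use several ideas from elsewhere. The form of Theorem C is modeled on the key one-edge inequality of \cite{GL}. Induction at an extremal choice of fields was used for a different Ising inequality by Ding, Song and Sun \cite{DSS}. Lemma~\ref{LEM:MONO}(ii) is a case of the conditional correlation inequalities of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. Passing from real influence bounds to zero-free neighborhoods is an established theme; see \cite{LSS} and the recent work of Shao and Shi \cite{SS}. Theorem B adapts the contraction method of Asano and Ruelle \cite{As,Ru} to more than two states.

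We do not treat negative fields or antiferromagnetic couplings. Nor do we describe the global shape of the zeros of an individual lattice, a question raised in \cite{PR}.

\subsection{Structure of the paper}
Section~\ref{SEC:BACKGROUND} contains the monotonicity properties that we need. Theorem A and the Corollary are deduced from Theorems B and C in Section~\ref{SEC:A}. Those two theorems are proved in Sections~\ref{SEC:B} and~\ref{SEC:C}, independently of Section~\ref{SEC:A}. A calculus lemma is postponed to Appendix~\ref{APP}.

\section{Background on the random-cluster model and initial consequences}\label{SEC:BACKGROUND}

\subsection{The random-cluster model}
The random-cluster measure with cluster weight $Q\geq1$ gives a set of edges $A$ probability proportional to
\[
Q^{k(A)}\prod_{e\in A}(e^{J_e}-1),
\]
where $k(A)$ is the number of components of $(V,A)$. A positive function $\omega$ on sets is \emph{log-supermodular} if $\omega(A\cup A')\,\omega(A\cap A')\geq\omega(A)\,\omega(A')$. We use the following standard facts; see \cite[Chapters 1--3]{Gr}.
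\begin{itemize}
\item[(R1)] Under a log-supermodular probability measure, increasing functions are positively correlated. This remains true after conditioning on the values of some coordinates (the FKG inequality). Random-cluster measures are log-supermodular, and the probability of an increasing event is non-decreasing in each $J_e\geq0$.
\item[(R2)] If $\omega$ is log-supermodular, then so is $F\mapsto\sum_{A\subset F}\omega(A)$. This follows from the four functions theorem \cite{AD}.
\item[(R3)] Suppose that all $h_v\geq0$. Add a ghost vertex $g$ of color $0$, joined to each $v$ by an edge with coupling $h_v$. Sample $\sigma$ from $P$, and independently declare each edge with equally colored ends \emph{open} with probability $1-e^{-J_e}$. The open edges then have the random-cluster law with $Q=q$. Given them, the clusters not containing $g$ have independent uniform colors.
\end{itemize}

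\subsection{Rooted graphs}
Fix a root $u\in V$. Let $Z^c$ be the part of the sum (\ref{EQN:Z}) with $\sigma(u)=c$, with the factor $z_u$ omitted. Set
\[
s=\log(Z^0/Z^1),\qquad\mbox{so that}\qquad x_u=h_u+s .
\]
The function $s$ does not depend on $h_u$. We write $\partial_v$ for $\partial/\partial h_v$.

\begin{lemma}\label{LEM:MONO}
Suppose that all fields are non-negative.
\begin{itemize}
\item[(i)] The function $s$ is non-negative and is non-decreasing in every field and every coupling.
\item[(ii)] Let $e$ be an edge joining $u$ to $w$, and put
\[
\beta=\frac{P(\sigma(w)\neq0\mid\sigma(u)=1)}{P(\sigma(w)=1\mid\sigma(u)=1)} .
\]
Then $1\leq\beta\leq1+(q-2)t_e$, and $\beta$ is non-decreasing in every field.
\end{itemize}
\end{lemma}

\begin{proof}
Take $h_u=0$. By (R3), the probability that $u$ is joined to $g$ by open edges equals
\[
P(\sigma(u)=0)-P(\sigma(u)=1)=\frac{e^s-1}{e^s+a}.
\]
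Claim (i) now follows from (R1).

Claim (ii) is trivial for $q=2$. For $q\geq3$ we have $\beta=1+(q-2)\delta$ with $\delta=Z_{12}/Z_{11}$, where $Z_{1c}$ is the total weight of the configurations with $\sigma(u)=1$ and $\sigma(w)=c$. Sort the configurations by the set $U\supset\{u,w\}$ of vertices of non-zero color, and let $E(U)$ be the set of edges with both ends in $U$. Expanding over those edges shows that $Z_{11}$ is a constant multiple of
\[
\sum_U m(U)\sum_{A\subset E(U)}\omega(A),\qquad\mbox{where}\qquad m(U)=\prod_{f\in E(V\setminus U)}e^{J_f}\prod_{v\in U}az_v .
\]
Here $\omega$ is the random-cluster weight with $Q=a$ on the graph in which $u$ and $w$ are identified. The same formula gives $Z_{12}$ if we keep only the sets $A$ that do not join $u$ to $w$ in $\Gamma$.

Thus $\delta$ is the expectation of $\varphi(U)$, where $U$ has law proportional to $m(U)\sum_{A\subset E(U)}\omega(A)$, and $\varphi(U)$ is the $\omega$-probability, given $A\subset E(U)$, that $A$ does not join $u$ to $w$. By (R1), $\varphi$ is non-increasing. The function $m$ is log-supermodular. So is the inner sum, by (R2) and the relations
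\[
E(U\cap U')=E(U)\cap E(U'),\qquad E(U\cup U')\supset E(U)\cup E(U').
\]
Therefore (R1) gives $\partial_v\delta=-{\rm Cov}(\varphi(U),\mathbf{1}_{v\in U})\geq0$.

The same representation shows that $\delta\leq1$ on every graph, in particular on $\Gamma$ with $e$ deleted. Restoring $e$ multiplies $Z_{12}$ by $t_e$ and does not change $Z_{11}$. Hence $\delta\leq t_e$.
\end{proof}

\section{Proof of Theorem A}\label{SEC:A}

Fix $h_0>h_c$. Call a weighted graph \emph{admissible} if its maximum degree is at most $\Delta$, its couplings are positive, and its fields are at least $h_0$. For an admissible graph with root $u$ put
\[
R=e^{-x_u}=z_uZ^1/Z^0\in(0,1),\qquad \chi=-\sum_{v\in V}\partial_vR .
\]
Then $Z_\Gamma=Z^0(1+aR)$. Lemma~\ref{LEM:MONO}(i) and Theorem C give
\begin{equation}\label{EQN:CHI}
0\leq\chi\leq\frac{R\,(\log(1/R)-h_1)}{h_0-h_c}\leq M:=\frac{1+|h_1|}{h_0-h_c}.
\end{equation}
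We will express $R$ through the corresponding ratios for smaller admissible graphs. The bound (\ref{EQN:CHI}) will then show that this recursion is stable under complex perturbations.

\subsection{A recursion for arbitrary graphs}
Let $\PP$ be the joint law of colors and open edges in (R3), conditioned on $\sigma(u)=0$. Let $C$ be the cluster of $u$ formed by the open edges of $\Gamma$, ignoring the ghost, and write $z^C=\prod_{v\in C}z_v$. Recoloring $C$ from $0$ to $1$ is a bijection onto the configurations with $\sigma(u)=1$, and it multiplies the weight by $z^C$. Hence
\begin{equation}\label{EQN:RC}
R=\E[z^C].
\end{equation}

We reveal $C$ one edge at a time. Order the edges and start with $B=\{u\}$. At each step, examine the first unexamined edge $e$ with exactly one end in $B$, and let $w$ be its other end. If $e$ is open, add $w$ to $B$. When no such edge remains we have $B=C$.

A \emph{node} $\nu$ is a possible history before one of these steps. It determines $B$, $e$ and $w$. Let $\Gamma_\nu$ be the graph $\Gamma-B$ rooted at $w$, where the field at each vertex $v$ is increased by the couplings of all unexamined edges other than $e$ that join $v$ to $B$. This graph is admissible and has fewer vertices than $\Gamma$. Denote its ratio and its derivative by $R_\nu$ and $\chi_\nu$.

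Let $\eta_\nu$ be the indicator that $e$ is open. Given $\nu$, all of $B$ has color $0$, and the examined edges contribute constant factors. The edge $e$ contributes $t_e$ if it is closed and $(1-t_e)\mathbf{1}_{\sigma(w)=0}$ if it is open. Therefore
\begin{equation}\label{EQN:ODDS}
\pi_\nu:=\PP(\eta_\nu=1\mid\nu)=\frac{o_\nu}{1+o_\nu},\qquad\mbox{where}\qquad o_\nu=\frac{e^{J_e}-1}{1+aR_\nu}.
\end{equation}
Together, (\ref{EQN:RC}) and (\ref{EQN:ODDS}) express $R$ as a rational function of the $z_v$ and the $o_\nu$. Replacing $z_v$ by $z_v^\bullet$ and $o_\nu$ by $o_\nu(1+\zeta_\nu)$ turns this function into
\[
\F(\zeta,z^\bullet)=\E\Big[(z^\bullet)^C\prod_{\nu\ {\rm visited}}\frac{1+\eta_\nu\zeta_\nu}{1+\pi_\nu\zeta_\nu}\Big].
\]
Let $L_\nu=-\frac{\partial\F}{\partial\zeta_\nu}(0,z)$ and $r=(1-e^{-h_0})/8$.

\begin{lemma}\label{LEM:F}
We have:
\begin{itemize}
\item[(i)] $|\F|\leq1$ on the polydisc $|\zeta_\nu|\leq r$, $|z_v^\bullet-z_v|\leq r$;
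\item[(ii)] $L_\nu\geq0$ and $\sum_\nu L_\nu\leq\sqrt R/r$;
\item[(iii)] $\displaystyle\sum_\nu L_\nu\frac{a\chi_\nu}{1+aR_\nu}\leq\chi-R$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varrho=1-4r$, and let $\Pi$ be the sum of $\pi_\nu$ over the visited nodes. The factor $\varrho^{\eta_\nu}/(1-4r\pi_\nu)$ has mean one given $\nu$, so the product of these factors over the visited nodes has mean one. Exactly $|C|-1$ examined edges are open. Thus
\begin{equation}\label{EQN:MOMENT}
\E\big[\varrho^{|C|-1}e^{4r\Pi}\big]\leq1 .
\end{equation}
On the polydisc we have $|z_v^\bullet|(1+r)\leq\varrho$ and $|1+\pi_\nu\zeta_\nu|^{-1}\leq e^{4r\pi_\nu}$. This proves (i).

Differentiating $\F$ gives $L_\nu=-\PP(\nu)\,{\rm Cov}(\eta_\nu,z^C\mid\nu)$. Under $\PP$ the open edges have the random-cluster law on the graph with $u$ identified with the ghost, and $z^C$ is a decreasing function of them. So $L_\nu\geq0$ by (R1). By the Cauchy-Schwarz inequality, the bound $(4r\Pi)^2\leq e^{4r\Pi}$ and (\ref{EQN:MOMENT}),
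\[
\sum_\nu L_\nu=\E\big[z^C(\Pi-|C|+1)\big]\leq\E[z^C\Pi]\leq\sqrt{R\ \E[z^C\Pi^2]}\leq\frac{\sqrt R}{4r}.
\]

Finally, add the same amount to every field of $\Gamma$. This adds that amount to every field of each $\Gamma_\nu$. The chain rule gives
\[
\chi=\E\big[|C|\,z^C\big]+\sum_\nu L_\nu\frac{a\chi_\nu}{1+aR_\nu},
\]
and the first term on the right is at least $R$.
\end{proof}

\subsection{The zero-free neighborhood}

\begin{proof}[Proof of Theorem A(i)]
A superscript $\bullet$ indicates evaluation at parameters satisfying (\ref{EQN:PERT}). Put $c_0=2r^2/a^2$. We prove by induction on $|V|$ that, if $\epsilon$ is small enough, every admissible rooted graph satisfies
\begin{equation}\label{EQN:IND}
Z_\Gamma^\bullet\neq0,\qquad (Z^0)^\bullet\neq0,\qquad|R^\bullet-R|\leq\sqrt\epsilon\,(\chi+c_0).
\end{equation}
The constants in $O(\cdot)$, and hence the choice of $\epsilon$, depend only on $q$, $r$ and $M$.

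Condition (\ref{EQN:PERT}) is preserved when couplings are added to fields, so the induction hypothesis applies to each $\Gamma_\nu$. It also gives $(Z^0)^\bullet\neq0$, since $Z^0$ is the partition function of $\Gamma-u$ with increased fields. (The empty graph has partition function $1$.)

For $\epsilon\leq1/2$, condition (\ref{EQN:PERT}) implies
\[
|z_v^\bullet-z_v|\leq\epsilon\qquad\mbox{and}\qquad\frac{e^{J_e^\bullet}-1}{e^{J_e}-1}=1+O(\epsilon).
\]
Define $\zeta_\nu$ by $o_\nu^\bullet=o_\nu(1+\zeta_\nu)$. By (\ref{EQN:ODDS}), (\ref{EQN:CHI}) and the induction hypothesis,
\begin{equation}\label{EQN:ZETA}
|\zeta_\nu|\leq\sqrt\epsilon\ \frac{a(\chi_\nu+c_0)}{1+aR_\nu}+O(\epsilon)=O(\sqrt\epsilon).
\end{equation}
The recursion is an identity between rational functions of the $z_v$ and $t_e$, and none of its denominators vanishes at the perturbed parameters. Hence $R^\bullet=\F(\zeta,z^\bullet)$.

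Restrict $\F$ to complex lines and use Lemma~\ref{LEM:F}(i) with the Cauchy estimates. This gives
\[
\Big|R^\bullet-R+\sum_\nu L_\nu\zeta_\nu\Big|\leq\frac{2\max_\nu|\zeta_\nu|^2}{r^2}+\frac{2\epsilon}{r}=O(\epsilon).
\]
Now (\ref{EQN:ZETA}) and Lemma~\ref{LEM:F}(ii),(iii) yield
\[
|R^\bullet-R|\leq\sqrt\epsilon\,\Big(\chi-R+\frac{ac_0}{r}\sqrt R\Big)+O(\epsilon)\leq\sqrt\epsilon\,\Big(\chi+\frac{a^2c_0^2}{4r^2}\Big)+O(\epsilon).
\]
Since $a^2c_0^2/(4r^2)=c_0/2$, the last inequality in (\ref{EQN:IND}) follows for small $\epsilon$. In particular $1+aR^\bullet\neq0$, and so $Z_\Gamma^\bullet\neq0$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\Gamma_n=(V_n,E_n)$ be boxes exhausting $\mathbb{Z}^d$. By Theorem A(i), each $(J,h)$ in the stated region is the center of a complex bidisc on which no $Z_{\Gamma_n}$ vanishes. The functions $|V_n|^{-1}\log Z_{\Gamma_n}$ are holomorphic there, and their real parts are uniformly bounded above. They converge at real points. By Montel's theorem they converge on the whole bidisc to a holomorphic function.
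\end{proof}

\subsection{Accumulation of zeros}

\begin{proof}[Proof of Theorem A(ii)]
Part (i) and Theorem B show that $[0,z_c)$ is disjoint from $\mathcal{B}(q,\Delta)$. For a path with $n$ vertices, $Z_\Gamma\to1+az^n$ as the couplings tend to infinity. Hence $1\in\mathcal{B}(q,\Delta)$, which settles the case $q=2$. Since $\mathcal{B}(q,\Delta)$ is closed, it remains to show that it contains $e^{-h}$ when $q\geq3$ and $0<h<h_c$.

Let $k=\Delta-1$. Consider the rooted Cayley Tree of depth $n$ with branching number $k$ and a common edge parameter $t\in(0,1)$. Put $b=1+(q-2)t$ and $y=\frac12\log b$. The values $x_n$ of (\ref{EQN:X}) at the root satisfy
\[
x_0=h,\qquad x_{n+1}=h+k\Phi_t(x_n),\qquad\mbox{where}\qquad\Phi_t(x)=\log\frac{e^x+at}{te^x+b}.
\]
For $k=2$ this is the renormalization mapping of \cite{PR} in a logarithmic coordinate. We have $\Phi_t(0)=0$ and
\[
\Phi_t'(x)=\frac{b-at^2}{b+at^2+te^x+abte^{-x}}>0 .
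\]
This derivative is strictly increasing on $[0,y_0+y]$. Using $t\sqrt{a/b}=\sinh y/\sinh y_0$, we find
\[
\Phi_t'(0)=\frac{1-t}{1+at},\qquad\Phi_t'(y_0+y)=\frac{\sinh y_0-\sinh y}{\sinh y_0+\sinh y},\qquad\Phi_t(y_0+y)=y_0-y .
\]

Define $t_1$ by $k\Phi_{t_1}'(0)=1$, and define $t_2$ by $y=y_*$. By (\ref{EQN:Y}), the latter condition means that $k\Phi_{t_2}'(y_0+y_*)=1$. Both displayed values of $\Phi_t'$ decrease with $t$. It follows that $t_1<t_2$, and that for each $t\in[t_1,t_2]$ there is a unique $\xi(t)\in[0,y_0+y]$ with $k\Phi_t'(\xi(t))=1$.

The continuous function $\xi(t)-k\Phi_t(\xi(t))$ equals $0$ at $t_1$. At $t_2$ it equals $y_0+y_*-k(y_0-y_*)=h_c$. Fix a value of $t$ at which it equals $h$. Then $\xi=\xi(t)$ is a neutral fixed point of $x\mapsto h+k\Phi_t(x)$. There is no fixed point in $[0,\xi)$, because $x-k\Phi_t(x)$ is strictly increasing on $[0,\xi]$. Therefore $x_n$ increases to $\xi$. With $t$ held fixed,
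\[
\frac{dx_{n+1}}{dh}=1+k\Phi_t'(x_n)\frac{dx_n}{dh}\qquad\mbox{and}\qquad k\Phi_t'(x_n)\to1 .
\]
Hence $dx_n/dh\to\infty$.

Suppose that a disc $D$ centered at $e^{-h}$ is disjoint from $\mathcal{B}(q,\Delta)$. Let $Z_n$ be the partition function of the tree and let $R_n=e^{-x_n}$. Attach a new leaf to the root by an edge with parameter $\tau\in(0,1)$. The resulting tree has maximum degree at most $\Delta$, and its partition function is
\[
Z_n(z)\,(1+az)\,\big(\tau+(1-\tau)f_n(z)\big),\qquad\mbox{where}\qquad f_n=\frac{1+azR_n}{(1+az)(1+aR_n)} .
\]
So the functions $f_n$ are holomorphic on $D$ and omit the negative real axis. They are bounded at the center of $D$, so by Montel's theorem their derivatives are bounded there too. But at the center we have $R_n\to e^{-\xi}$ and $dR_n/dz\to\infty$, while
\[
\frac{\partial f_n}{\partial R_n}=\frac{a(z-1)}{(1+az)(1+aR_n)^2}
\]
has a non-zero limit. This is a contradiction.
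\end{proof}

\section{Proof of Theorem B}\label{SEC:B}

The first statement is the case of the second in which $d_e(c,c')=J_e$ for $c\neq c'$ and $\lambda_v=(1,z_v,\dots,z_v)$. Let
\[
\mathcal{K}=\Big\{\lambda\in\mathbb{C}^X:\ \sum_{c\neq0}|\lambda(c)|<|\lambda(0)|\Big\}.
\]
Call a function $F:X^V\to\mathbb{C}$ \emph{stable} if $\sum_\sigma F(\sigma)\prod_v\lambda_v(\sigma(v))\neq0$ whenever all $\lambda_v\in\mathcal{K}$. By the triangle inequality, a function $f$ of one variable is stable if
\begin{equation}\label{EQN:DUAL}
f(0)\neq0\qquad\mbox{and}\qquad|f(c)|\leq|f(0)|\quad\mbox{for all }c\in X.
\end{equation}

\begin{lemma}\label{LEM:EDGE}
If $d$ is a metric on $X$, then $(c,c')\mapsto e^{-d(c,c')}$ is stable.
\end{lemma}

\begin{proof}
Fix $\lambda\in\mathcal{K}$ with $\lambda(0)=1$. We check (\ref{EQN:DUAL}) for $f(c)=\sum_{c'}e^{-d(c,c')}\lambda(c')$. Fix $c\neq0$ and let $t=e^{-d(0,c)}<1$. For $c'\neq0$ put $p=e^{-d(0,c')}$ and $p'=e^{-d(c,c')}$. The three triangle inequalities say that $tp'\leq p$, $tp\leq p'$ and $pp'\leq t$. The first two allow us to write
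\[
(p,p')=\alpha\,(1,t)+\alpha'\,(t,1)\qquad\mbox{with}\qquad\alpha,\alpha'\geq0 .
\]
The third gives $(1+t)(\alpha+\alpha')=p+p'\leq1+pp'\leq1+t$, so $\alpha+\alpha'\leq1$. Summing over $c'$, we obtain
\[
f(0)=(1+A)+tA'\qquad\mbox{and}\qquad f(c)=t(1+A)+A'
\]
with $|A|+|A'|<1$. Hence $|f(0)|^2-|f(c)|^2=(1-t^2)\big(|1+A|^2-|A'|^2\big)>0$.
\end{proof}

\begin{lemma}\label{LEM:CONTRACT}
Identifying two variables of a stable function gives a stable function.
\end{lemma}

\begin{proof}
Sum over all the other variables against fixed elements of $\mathcal{K}$. This leaves a stable function $F(c,c')$ of two variables. Fix $c\neq0$. Give both variables weight $1$ at $0$, weight $\zeta$ at $c$, and weight $0$ elsewhere. Stability shows that
\[
F(0,0)+\big(F(c,0)+F(0,c)\big)\zeta+F(c,c)\zeta^2
\]
has no root with $|\zeta|<1$. Thus $F(0,0)\neq0$ and, by considering the product of the roots, $|F(c,c)|\leq|F(0,0)|$. So $c\mapsto F(c,c)$ satisfies (\ref{EQN:DUAL}).
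\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{LEM:EDGE} and (\ref{EQN:DUAL}), the theorem holds for a disjoint union of edges and isolated vertices. Every graph arises from such a union by identifying vertices, so Lemma~\ref{LEM:CONTRACT} completes the proof.
\end{proof}

\section{Proof of Theorem C}\label{SEC:C}

We will prove a stronger inequality, in which each edge uses up a portion $\kappa(J_e)$ of the field at each of its ends. For $J\geq0$ put $b(J)=1+(q-2)e^{-J}$ and
\[
y(J)=\max\big\{y_*,\tfrac12\log b(J)\big\},\qquad H(J)=2y(J)-\frac{2\sinh y(J)}{\cosh y_*},\qquad\kappa(J)=\frac{H(J)-h_1}{2}.
\]
Also let
\[
\theta(\beta,\ell)=\frac{e^\ell-1}{e^\ell+\beta},
\]
with partial derivatives $\theta_\beta$ and $\theta_\ell$. The following calculus lemma is proved in Appendix~\ref{APP}.

\begin{lemma}\label{LEM:TECH}
We have:
\begin{itemize}
\item[(i)] $\kappa$ is continuously differentiable and non-decreasing, $\kappa(0)=0$, and $h_1+\Delta\sup\kappa=h_c$;
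\item[(ii)] if $J\geq0$, $1\leq\beta\leq b(J)$ and $\ell\geq0$, then $\kappa'(J)+\theta-\theta_\ell\cdot\big(\ell-H(J)\big)\geq0$.
\end{itemize}
\end{lemma}

Given a graph with root $u$, define
\[
K_v=\sum_{e\ni v}\kappa(J_e),\qquad\D=\sum_{v\neq u}(h_v-h_1-K_v)\,\partial_v,\qquad S=s+K_u-\D s .
\]
If $v$ has degree at most $\Delta$ and $h_v\geq h_c$, then Lemma~\ref{LEM:TECH}(i) gives
\begin{equation}\label{EQN:COEFF}
h_v-h_1-K_v\geq h_v-h_c\geq0 .
\end{equation}

\begin{proposition}\label{PROP:S}
Suppose that every vertex $v\neq u$ has degree at most $\Delta$ and field $h_v\geq h_c$. Then $S\geq0$. No assumption is made on the degree of $u$.
\end{proposition}

\begin{proof}
We use induction on the number of edges. If $u$ is isolated, then $S=0$. Otherwise choose an edge $e$ joining $u$ to some vertex $w$. Keep all other parameters fixed, and regard $S$ as a function of the coupling $J\in[0,J_e]$ of this edge and the field $h_w\in[h_c,\infty)$.

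\smallskip\noindent
{\bf Step 1: Boundary values.}
At $J=0$ the edge may be deleted, so $S\geq0$ by induction.

Both $Z^0$ and $Z^1$ are affine in $e^{-h_w}$, with positive constant terms. So $S$ extends continuously to $[0,J_e]\times[h_c,\infty]$, and the term of $\D s$ indexed by $w$ vanishes at $h_w=\infty$. There $w$ has color $0$, and $s$ equals $\tilde s$ plus the sum of the couplings between $u$ and $w$. Here a tilde refers to $\Gamma-w$, with each field increased by the couplings to $w$. In that graph the fields are no smaller and the $K_v$ are no larger. Since $\partial_v\tilde s\geq0$ by Lemma~\ref{LEM:MONO}(i), we get $S\geq\tilde S\geq0$ at $h_w=\infty$.

Suppose for contradiction that the minimum of $S$ is negative. It is then attained at a point with $J>0$ and $h_w<\infty$. At that point
\begin{equation}\label{EQN:MIN}
S<0,\qquad\partial_JS\leq0,\qquad\partial_wS\geq0 .
\end{equation}

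\smallskip\noindent
{\bf Step 2: The two derivatives.}
For $c=0,1$ let $p_c=P(\sigma(w)=c\mid\sigma(u)=c)$. Take $\beta$ as in Lemma~\ref{LEM:MONO}(ii), and put
\[
\ell=\log(p_0/p_1),\qquad\Sigma=p_0+\beta p_1 .
\]
Differentiating $\log Z^0$ and $\log Z^1$ gives
\[
\partial_Js=p_0-p_1=\Sigma\,\theta(\beta,\ell)\qquad\mbox{and}\qquad\partial_ws=\Sigma-1 .
\]
By Lemma~\ref{LEM:MONO} and (\ref{EQN:COEFF}), we have $\ell\geq0$, $1\leq\beta\leq b(J)$ and $\D\beta\geq0$. In particular $\theta\geq0$ and $\theta_\beta\leq0$.

The coefficient of $\partial_w$ in $\D$ has derivative $1$ in $h_w$ and derivative $-\kappa'(J)$ in $J$. Therefore
\[
\partial_wS=-\D\Sigma\qquad\mbox{and}\qquad\partial_JS=\Sigma\theta-\D(\Sigma\theta)+\kappa'(J)\,\Sigma .
\]
By (\ref{EQN:MIN}) we have $\D\Sigma\leq0$. Thus
\begin{equation}\label{EQN:DJ}
\partial_JS=\Sigma\big(\kappa'(J)+\theta-\theta_\ell\,\D\ell-\theta_\beta\,\D\beta\big)-\theta\,\D\Sigma\ \geq\ \Sigma\big(\kappa'(J)+\theta-\theta_\ell\,\D\ell\big).
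\end{equation}

\smallskip\noindent
{\bf Step 3: Contracting the edge.}
Let $\hat s$ belong to the graph obtained by merging $w$ into the root and deleting all edges between $u$ and $w$. From the definitions of $p_0$ and $p_1$,
\[
\ell=h_w+\hat s-s .
\]
The merged graph has fewer edges. Its non-root vertices keep their degrees, fields and values of $K_v$, while the value of $K$ at its root is at most $K_u+K_w-2\kappa(J)$. As $\hat s$ does not depend on $h_w$, the induction hypothesis gives
\[
\D\hat s\leq\hat s+K_u+K_w-2\kappa(J).
\]
We also have $\D h_w=h_w-h_1-K_w$ and $\D s=s+K_u-S$. Combining these three relations,
\[
\D\ell\leq\ell-h_1-2\kappa(J)+S<\ell-H(J).
\]
Since $\Sigma>0$ and $\theta_\ell>0$, inequality (\ref{EQN:DJ}) and Lemma~\ref{LEM:TECH}(ii) now give $\partial_JS>0$. This contradicts (\ref{EQN:MIN}).
\end{proof}

\begin{proof}[Proof of Theorem C]
By (\ref{EQN:COEFF}), Lemma~\ref{LEM:MONO}(i) and Proposition~\ref{PROP:S},
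\[
\sum_{v\neq u}(h_v-h_c)\,\partial_vs\leq\D s\leq s+K_u\leq s+h_c-h_1 .
\]
Add $h_u-h_c$ to both sides and recall that $x_u=h_u+s$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{LEM:TECH}}\label{APP}

\noindent
{\bf Proof of Claim (i).}
The function $2y-2\sinh y/\cosh y_*$ is decreasing for $y\geq y_*$, and its derivative vanishes at $y_*$. So $H$ is continuously differentiable and non-decreasing. By (\ref{EQN:Y}) we have $H(0)=h_1$, and $\sup H=2y_*-2\tanh y_*$. Hence
\[
\sup\kappa=y_*-y_0+\frac{2}{\Delta-2}\tanh y_*,
\]
which gives $h_1+\Delta\sup\kappa=2y_0+\Delta(y_*-y_0)=h_c$.

\smallskip\noindent
{\bf Proof of Claim (ii).}
Write $b=b(J)$ and $H=H(J)$. We have
\[
\theta_\ell=\frac{(1+\beta)e^\ell}{(e^\ell+\beta)^2}\leq\frac{1+\beta}{4\beta}\qquad\mbox{and}\qquad\frac{\partial}{\partial\ell}\Big(\ell-\frac{\theta}{\theta_\ell}\Big)=-\frac{(e^\ell-1)(e^\ell-\beta)}{(1+\beta)e^\ell}.
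\]
So the maximum of $\ell-\theta/\theta_\ell$ over $\ell\geq0$ is attained at $e^\ell=\beta$. It equals
\[
\gamma(\beta)=\log\beta-2\,\frac{\beta-1}{\beta+1},
\]
which is an increasing function with $\gamma(e^{2y})=2y-2\tanh y$. Consequently
\[
\theta_\ell\cdot(\ell-H)-\theta\leq\max\{0,\psi(\beta)\},\qquad\mbox{where}\qquad\psi(\beta)=\frac{1+\beta}{4\beta}\big(\gamma(\beta)-H\big).
\]
Since $\kappa'\geq0$, it suffices to prove that $\psi(\beta)\leq\kappa'(J)$ for $1\leq\beta\leq b$.

If $b\leq e^{2y_*}$, then $H=\gamma(e^{2y_*})\geq\gamma(\beta)$, so $\psi(\beta)\leq0$.

Now suppose that $b=e^{2y}$ with $y_*<y\leq y_0$. Then $dy/dJ=-e^{-y}\sinh y$, and a direct calculation gives
\[
\kappa'(J)=e^{-y}\sinh y\,\Big(\frac{\cosh y}{\cosh y_*}-1\Big)=\psi(b).
\]
Moreover $4\beta^2\psi'(\beta)=\beta-1-\log\beta+H$ is increasing for $\beta\geq1$. So the maximum of $\psi$ on $[1,b]$ is attained at an endpoint. It remains to check that
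\[
\psi(b)-\psi(1)=\frac{b-1}{2b}\Big(y+y\coth y-1-\frac{\sinh y}{\cosh y_*}\Big)
\]
is non-negative. Because $\Delta\geq3$, we have $\sinh y\leq\sinh y_0\leq3\sinh y_*$. It is therefore enough to show that
\begin{equation}\label{EQN:LAST}
G(y):=\frac{3\sinh y}{\sqrt{9+\sinh^2y}}\leq y+y\coth y-1\qquad\mbox{for all }y>0 .
\end{equation}

For $y\geq2$ we have $G(y)\leq3\leq2y-1$, which implies (\ref{EQN:LAST}). Next, the function
\[
\frac{y\coth y-1}{y^2}=\sum_{n\geq1}\frac{2}{y^2+\pi^2n^2}
\]
is decreasing and exceeds $0.26$ at $y=2$. So for $y\leq2$ the right side of (\ref{EQN:LAST}) is at least $y+y^2/4$. We finish by treating two ranges.
\begin{itemize}
\item The function $(\sinh y-y)/y^2$ is increasing and is less than $0.22$ at $y=1.2$. Hence $G(y)\leq\sinh y\leq y+y^2/4$ for $y\leq1.2$.
\item The derivative $G'(y)=27\cosh y\,(8+\cosh^2y)^{-3/2}$ is largest when $\cosh y=2$, where it equals $3\sqrt3/4<1.3$. Hence $G(y)\leq1.3\,y\leq y+y^2/4$ for $1.2\leq y\leq2$.
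\end{itemize}
This proves (\ref{EQN:LAST}) and the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete}, 43:183--185, 1978.

\bibitem{As} T. Asano. Lee-Yang theorem and the Griffiths inequality for the anisotropic Heisenberg ferromagnet. \emph{Phys. Rev. Lett.}, 24:1409--1411, 1970.

\bibitem{BBL} A. Bakchich, A. Benyoussef, and L. Laanait. Phase diagram of the Potts model in an external magnetic field. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 50:17--35, 1989.

\bibitem{Ba} A. Barvinok. On the dependence of the zero-free region of a partition function on the external field. arXiv:2608.03687, 2026.

\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om, and J. Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms}, 29:417--435, 2006.

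\bibitem{BBCKK} M. Biskup, C. Borgs, J. T. Chayes, L. J. Kleinwaks, and R. Koteck\'y. General theory of Lee-Yang zeros in models with first-order phase transitions. \emph{Phys. Rev. Lett.}, 84:4794--4797, 2000.

\bibitem{BCC} M. Biskup, L. Chayes, and N. Crawford. Mean-field driven first-order phase transitions in systems with long-range interactions. \emph{J. Stat. Phys.}, 122:1139--1193, 2006.

\bibitem{CHJR} I. Chio, C. He, A. L. Ji, and R. K. W. Roeder. Limiting measure of Lee-Yang zeros for the Cayley tree. \emph{Comm. Math. Phys.}, 370:925--957, 2019.

\bibitem{DSS} J. Ding, J. Song, and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{GRW} D. Gandolfo, J. Ruiz, and M. Wouts. Limit theorems and coexistence probabilities for the Curie-Weiss Potts model with an external field. \emph{Stochastic Process. Appl.}, 120:84--104, 2010.

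\bibitem{GAS} R. G. Ghulghazaryan, N. S. Ananikian, and P. M. A. Sloot. Yang-Lee zeros of the $Q$-state Potts model on recursive lattices. \emph{Phys. Rev. E}, 66:046110, 2002.

\bibitem{GHS} R. B. Griffiths, C. A. Hurst, and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.}, 11:790--795, 1970.

\bibitem{Gr} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{GLL} H. Guo, J. Liu, and P. Lu. Zeros of ferromagnetic 2-spin systems. arXiv:1907.06156, 2019.

\bibitem{GL} H. Guo and P. Lu. Uniqueness, spatial mixing, and approximation for ferromagnetic 2-spin systems. arXiv:1511.00493, 2015.

\bibitem{HK} U. T. Hansen and F. R. Klausen. Strict monotonicity, continuity and bounds on the Kert\'esz line for the random-cluster model on $\mathbb{Z}^d$. arXiv:2206.07033, 2022.

\bibitem{KC} S.-Y. Kim and R. J. Creswick. Yang-Lee zeros of the $Q$-state Potts model in the complex magnetic field plane. \emph{Phys. Rev. Lett.}, 81:2000--2003, 1998.

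\bibitem{LY} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.}, 87:410--419, 1952.

\bibitem{LSS} J. Liu, A. Sinclair, and P. Srivastava. Fisher zeros and correlation decay in the Ising model. \emph{J. Math. Phys.}, 60:103304, 2019.

\bibitem{PR} D. Pannipitiya and R. Roeder. A dynamical approach to studying the Lee-Yang zeros for the Potts Model on the Cayley Tree. arXiv:2509.11505, 2025.

\bibitem{PeR} H. Peters and G. Regts. Location of zeros for the partition function of the Ising model on bounded degree graphs. \emph{J. Lond. Math. Soc.}, 101:765--785, 2020.

\bibitem{Ru} D. Ruelle. Extension of the Lee-Yang circle theorem. \emph{Phys. Rev. Lett.}, 26:303--304, 1971.

\bibitem{SS} S. Shao and K. Shi. Coupling independence implies zero-freeness. arXiv:2610.12456, 2026.

\end{thebibliography}

\end{document}
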